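# Maximal inequalities and ergodic theorems along the integer points of symmetric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $\ell^p$ maximal inequalities and pointwise ergodic theorems, for all $1<p<\infty$, for polynomial averages over the integer points of affine symmetric varieties. The examples include ternary quadrics and the matrices of a given determinant, which lie outside the range of Birch's theorem.

## 1. Introduction

This paper establishes an analogue of Bourgain's polynomial ergodic theorem in which the summation variable runs over the integer points of an affine symmetric variety. The earlier theorems known to us for averages over the solutions of a Diophantine equation need either a polynomial parametrization or many variables compared with the degree. We remove both requirements for the varieties of Duke–Rudnick–Sarnak [DRS] and Eskin–McMullen [EM]. The results are Theorem 1.2, Corollary 1.3 and Theorem 1.5.

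### 1.1. Basic setup

Let $\mathbf G\subset \mathrm{SL}_n$ be a connected semisimple algebraic group over $\mathbb Q$. Put $G=\mathbf G(\mathbb R)^\circ$ and $\Gamma=G\cap \mathrm{SL}_n(\mathbb Z)$. Let $v\in\mathbb Z^n$, and let $H$ be its stabilizer in $G$. We call $\Gamma v$ a *symmetric orbit* if the following conditions hold.

- **(S1)** $H$ is an open subgroup of the fixed group of an involution $\sigma$ of $G$.
- **(S2)** $G/H$ is not compact, and the only $\sigma$-stable ideals of $\mathfrak g=\operatorname{Lie}G$ are $0$ and $\mathfrak g$.
- **(S3)** $\Gamma\cap H$ is a lattice in $H$.

Let $V\subset\mathbb Z^n$ be a non-empty finite union of symmetric orbits. Fix any norm on $\mathbb R^n$ and set $V_N=\{y\in V:\|y\|\le N\}$. We only consider $N$ with $V_N\neq\emptyset$. For a polynomial map $P:\mathbb Z^n\to\mathbb Z^d$ with integer coefficients, define
$$M_Nf(x)=\frac1{|V_N|}\sum_{y\in V_N}f(x-P(y)),\qquad x\in\mathbb Z^d.\tag{1.1}$$

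### 1.2. Statement of the main results

**Theorem 1.2.** *For every $1<p<\infty$ and $f\in\ell^p(\mathbb Z^d)$,*
$$\big\|\sup_N|M_Nf|\big\|_{\ell^p}\le C\|f\|_{\ell^p}.$$
*The constant depends only on $p$, $V$, the norm and $\deg P$.*

The inequality fails at $p=1$, as one sees by taking $P(y)=y$ and $f=\mathbf 1_{\{0\}}$.

**Corollary 1.3.** *Theorem 1.2, and Theorem 1.5 below, hold for each of the following sets $V$, if it is non-empty. Here $m\ne0$ is an integer.*

1. *The solutions $y\in\mathbb Z^n$ of $Q(y)=m$, where $Q(y)={}^tyAy$ is a non-degenerate indefinite integral form and $n\ge3$. If $n=3$, we assume that $-m\det A$ is not a rational square.*
2. *The integer $k\times k$ matrices of determinant $m$, for $k\geq2$, and the symmetric ones, for $k\ge3$.*
3. *The group $\mathbf L(\mathbb Z)$, where $\mathbf L\subset\mathrm{SL}_k$ is a connected $\mathbb Q$-group whose real Lie algebra is simple and non-compact.*

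Indeed, these are the integer points of closed orbits of $\mathrm{SO}_Q$, $\mathrm{SL}_k\times\mathrm{SL}_k$, $\mathrm{SL}_k$ and $\mathbf L\times\mathbf L$, respectively. The stabilizers are symmetric subgroups without rational characters. By [BH], each set is a finite union of symmetric orbits.

### 1.3. Historical background

Bourgain [Bou] proved the maximal inequality and the pointwise theorem for polynomials on $\mathbb Z$. Polynomials of several variables were treated in [MT, MST, MSZ]. In the nilpotent theory [IMMS, Nil] the acting group is non-commutative, but the summation variable is still an unrestricted integer.

Averages over Diophantine sets were studied by Magyar, Stein and Wainger [MSW] for spheres, and by Magyar [Ma] for the level sets of positive forms. The closest result to ours is due to Cook [Co]. He proved the maximal inequality for all $p>1$ when $P(y)=y$ and $V$ is the zero set of a regular form of degree $k$ and Birch rank greater than $(k-1)2^k$.

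These works leave open what happens outside the range of Birch's theorem. The rank condition fails for quadrics in three or four variables. It also fails for every determinant, whose singular locus has codimension four. Our theorems cover these equations at non-zero levels, with the one exception stated in Corollary 1.3. They also allow $P$ of any degree, however few variables there are. We do not treat the cones $m=0$.

### 1.4. Applications in pointwise ergodic theory

Let $T_1,\dots,T_d$ be commuting invertible measure-preserving transformations of a $\sigma$-finite space $(\mathcal M,\mathfrak m)$. Write $T^a=T_1^{a_1}\cdots T_d^{a_d}$ and
$$\mathbf M_Nf(x)=\frac1{|V_N|}\sum_{y\in V_N}f(T^{P(y)}x).\tag{1.4}$$

**Theorem 1.5.** *Let $1<p<\infty$ and $f\in L^p(\mathcal M)$. Then $\|\sup_N|\mathbf M_Nf|\|_p\le C\|f\|_p$, with $C$ as in Theorem 1.2, and $\mathbf M_Nf$ converges almost everywhere and in $L^p$ as $N\to\infty$.*

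*Suppose in addition that $\mathfrak m(\mathcal M)=1$, that every finite-index subgroup of $\mathbb Z^d$ acts ergodically, and that no set $P(Gv)$, $v\in V$, lies in an affine hyperplane. Then the limit is $\int f\,d\mathfrak m$.*

Theorem 1.2 is the special case of the shifts on $\mathbb Z^d$.

### 1.5. Overview of the paper and methods

The proof has three parts.

1. Section 2 proves a Weyl inequality for sums over $\Gamma$. Its two stages, a bound for the set of large Fourier coefficients followed by the detection of a rational point, are modelled on the work of Bourgain, Furman, Lindenstrauss and Mozes [BFLM] on random walks. See He and de Saxcé [HS] for semisimple walks, and Kim [Ki] for affine lattices. We need a form adapted to norm balls and prove it from the spectral gap, without sum-product estimates.
2. Section 3 turns the Weyl inequality into variational estimates. It adapts the scheme of Mirek, Stein and Zorin-Kranich [MSZ, Section 3] and uses their Hilbert space valued form of the Ionescu–Wainger theorem [IW].
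3. Section 4 writes a smoothed ball in $V$ as a dominated superposition of one-parameter families of averages over $\Gamma$. This is what allows varieties of higher rank.

Appendix A contains the real-variable estimates.

### 1.6. Notation

We write $e(t)=e^{2\pi it}$. The letters $c,C$ denote positive constants that may change at each occurrence, and $A\lesssim B$ means $A\le CB$. Parameters $L,R$ are at least $2$, so constant factors can be absorbed in $L^C$ or $R^C$. The Dirac mass at $g$ is $\delta_g$.

For a sequence $(a_j)$, put
$$V^r(a_j)=\sup_{j_0<j_1<\cdots}\Big(\sum_l|a_{j_{l+1}}-a_{j_l}|^r\Big)^{1/r},\qquad \mathcal V(a_j)=\sup_j|a_j|+V^3(a_j).$$
The operator with multiplier $m$ is $\operatorname{Op}(m)$, and its norm on $\ell^p$ or $L^p$ is $\|m\|_{(p)}$.

## 2. Weyl's inequality on arithmetic groups

### 2.1. Weights and exponential sums

Fix a symmetric orbit $\Gamma v$. By (S2), $\mathfrak g$ has no compact factor, and it is either simple or the sum of two simple ideals exchanged by $\sigma$.

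Choose a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ preserved by $\sigma$, with maximal compact subgroup $K$ and the associated Euclidean norm. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian and let $\mathfrak a^+$ be a closed Weyl chamber. We call $X\in\mathfrak a^+$ *balanced* if its components in the simple ideals have equal length. Throughout this section $X$ is balanced, and constants do not depend on it.

Define $\kappa(g)\in\mathfrak a^+$ by $g\in K\exp(\kappa(g))K$. By [Ka, Lemma 2.3],
$$|\kappa(g_1gg_2)-\kappa(g)|\le|\kappa(g_1)|+|\kappa(g_2)|.\tag{2.1}$$
Put
$$\mathcal S(X,L)=\{g:|\kappa(g)-X|\le\log L\},\quad B_L=\mathcal S(0,L),\quad U_r=\exp\{Y\in\mathfrak g:|Y|\le r\}.$$
We always take $r\le r_0$, a small constant. Let $\psi_r$ be a smooth symmetric probability density supported in $U_r$, whose derivatives of each order are bounded by a power of $1/r$.

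Normalize Haar measure by $\operatorname{vol}(G/\Gamma)=1$. Let $\Delta(X)=e^{2\rho(X)}$, where $2\rho$ is the sum of the positive roots with multiplicity. The Cartan integration formula and a packing argument give
$$\Delta(X)\lesssim\operatorname{vol}\mathcal S(X,L)\le L^C\Delta(X),\qquad|\Gamma\cap\mathcal S(X,L)|\le L^C\Delta(X).\tag{2.2}$$
The volume bounds hold for all $X\in\mathfrak a^+$.

We use two results from the arithmetic theory. First, the Siegel sets of [Bor] provide fundamental domains $\mathcal F$ for $G/\Gamma$ and $\mathcal F_H$ for $H/(\Gamma\cap H)$ with
$$\operatorname{vol}(\mathcal F\setminus B_R)+\operatorname{vol}_H(\mathcal F_H\setminus B_R)\lesssim R^{-c}.\tag{2.3}$$

Second, let $\Gamma(q)$ be the principal congruence subgroup of level $q$. There is an $l$ such that, for all $q$, all $g\in\mathcal S(X,L)$ and all $\Psi,\Psi'\in C_c^\infty(G/\Gamma(q))$,
$$\Big|\int\Psi(x)\Psi'(gx)\,dx-\frac{\int\Psi\int\Psi'}{[\Gamma:\Gamma(q)]}\Big|\le L^Ce^{-c|X|}\|\Psi\|_{W^{l,2}}\|\Psi'\|_{W^{l,2}}.\tag{2.4}$$
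This is property $(\tau)$ [BS, Cl], for the simply connected cover, combined with the decay of matrix coefficients [KM, Theorem 3.4]. Since $X$ is balanced, a gap for one simple factor on each invariant summand suffices.

We next linearize $P$. Let $\tau$ be the sum of the tensor powers of orders $0,\dots,\max(1,\deg P)$ of the representation on $\mathbb R^n$. Let $e_0$ be the equivariant projection onto the invariant vectors, which is rational, and put $\pi(g)=\tau(g)-e_0$.

The real span $E$ of $\pi(G)$ is a semisimple algebra with unit $\pi(1)$. Write $E=\bigoplus_iE_i$ with $E_i$ simple, and let $\pi_i$ be the components of $\pi$. No $\pi_i$ is trivial, so the two-sided ideal spanned by the elements $\pi(g)-\pi(1)$ is all of $E$. By Borel density, $\pi(\Gamma)$ generates a lattice $\Lambda\subset E$. Put $d_E=\dim E$ and $\mathbb T=E^*/\Lambda^*$.

Let $\lambda_i$ be the highest restricted weight of $\pi_i$. Then
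$$c|X|\le\lambda_i(X)\le C|X|,\qquad L^{-C}\le e^{-\lambda_i(X)}\|\pi_i(g)\|\le L^C\quad(g\in\mathcal S(X,L)).\tag{2.5}$$
Give $E^*$ a Euclidean norm for which the $E_i^*$ are orthogonal. Define
$$D_X\theta=(e^{\lambda_i(X)}\theta_i)_i,\qquad\|\xi\|_X=\min_{b\in\Lambda^*}|D_X(\xi-b)|.$$

**Definition 2.6.** A *sequence of type $(X,L)$* is a function $\nu:\Gamma\to\mathbb C$ supported in $\mathcal S(X,L)$ with $|\nu|\le L/\Delta(X)$. A *weight of type $(X,L)$* is a function $w:G\to\mathbb C$ with the same two properties such that
$$|w(ugu')-w(g)|\le Lr/\Delta(X)\qquad(g\in G,\ u,u'\in U_r,\ r\le r_0).$$

We write
$$\widehat\nu(\xi)=\sum_{\gamma\in\Gamma}\nu(\gamma)e(\xi\cdot\pi(\gamma)),\qquad I_w(\theta)=\int_Gw(g)e(\theta\cdot\pi(g))\,dg,$$
and $\widehat w$ refers to the restriction of $w$ to $\Gamma$. There is a fixed integer $M$ such that $\pi(\gamma)$ modulo $q\Lambda$ depends only on $\gamma\Gamma(Mq)$. For $\alpha\in\mathbb T$ of finite order $q(\alpha)$, let $\mathfrak G(\alpha)$ be the mean of $e(\alpha\cdot\pi(\gamma))$ over $\Gamma/\Gamma(Mq(\alpha))$.

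**Theorem 2.7.** *We have $|\mathfrak G(\alpha)|\lesssim q(\alpha)^{-c}$. If $w$ is a weight of type $(X,L)$ and $|\widehat w(\xi)|\ge1/L$, then $\xi=\alpha+\theta$ with $q(\alpha)+|D_X\theta|\le L^C$.*

The rest of the section proves this theorem.

### 2.2. Major arcs

For a weight $w$ of type $(X,L)$, put $w_r=\psi_r*w*\psi_r$. By (2.2),
$$\|w-w_r\|_{L^1(G)}+\|w-w_r\|_{\ell^1(\Gamma)}\le L^Cr.\tag{2.8}$$

**Lemma 2.9.** *Let $\phi_1,\phi_2$ be supported in $B_4$ and bounded by $1$, and let $W=\phi_1*\delta_g*\phi_2$. Uniformly in $g,h\in G$,*
$$\|W\|_\infty\lesssim\Delta(\kappa(g))^{-1},\qquad\sum_{\gamma\in\Gamma}\big(|W(\gamma h)|+|W(h\gamma)|\big)\lesssim1.$$

*Proof.* We have
$$W(x)=\int\phi_1(xu^{-1}g^{-1})\phi_2(u)\,du=\int\phi_1(u)\phi_2(g^{-1}u^{-1}x)\,du.$$
Every left or right translate of $B_4$ contains $O(1)$ points of $\Gamma$. This gives the second bound.

The function $W'=\mathbf 1_{B_8}*\delta_g*\mathbf 1_{B_8}$ is at least $|W(x)|$ on $B_2xB_2$, which contains $\mathcal S(\kappa(x),2)$. As $\int W'\lesssim1$, (2.2) gives $|W(x)|\lesssim\Delta(\kappa(x))^{-1}$. Finally, $|\kappa(x)-\kappa(g)|\lesssim1$ on the support of $W$. ∎

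**Lemma 2.10.** *For a weight $w$ of type $(X,L)$,*
$$|\widehat w(\alpha+\theta)-\mathfrak G(\alpha)I_w(\theta)|\le\big(Lq(\alpha)(1+|D_X\theta|)\big)^Ce^{-c|X|}.$$

*Proof.* This is the usual counting argument [DRS, EM, GN]. By (2.5), $w'=w\,e(\theta\cdot\pi)$ is a weight of type $(X,L')$ with $L'=L^C(1+|D_X\theta|)$. Put $q'=Mq(\alpha)$. For $\gamma_0\in\Gamma$, unfolding gives
$$\sum_{\gamma\in\gamma_0\Gamma(q')}w'_r(\gamma)=\int_Gw'(g)\int_{G/\Gamma(q')}\Psi(x)\Psi'(gx)\,dx\,dg,$$
where $\Psi(x)=\sum_{\gamma\in\Gamma(q')}\psi_r(x\gamma)$ and $\Psi'(x)=\Psi(x\gamma_0^{-1})$. Both functions have integral $1$ and Sobolev norm at most $r^{-C}$. By (2.4) and (2.8),
$$\Big|\sum_{\gamma\in\gamma_0\Gamma(q')}w'(\gamma)-\frac{I_w(\theta)}{[\Gamma:\Gamma(q')]}\Big|\le L'^C\big(r+r^{-C}e^{-c|X|}\big).$$
Take $r=r_0e^{-c'|X|}$ with $c'$ small. Multiply by $e(\alpha\cdot\pi(\gamma_0))$ and sum over the at most $q'^{n^2}$ cosets. ∎

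**Lemma 2.11.** *For a weight $w$ of type $(X,L)$, we have $|I_w(\theta)|\le L^C(1+|D_X\theta|)^{-c}$.*

*Proof.* Consider the analytic functions
$$F(u,u')=\theta'\cdot\big(\pi(u)x\pi(u')\big),\qquad|\theta'|=1,\quad\|x_i\|=1\text{ for all }i.$$
If $F$ were constant, $\theta'$ would vanish on all the elements $(\pi(u)-\pi(1))x\pi(u')$. These span $ExE=E$, so $F$ is not constant.

By compactness, there is an $l$ such that each $F$ has a derivative of order between $1$ and $l$, in exponential coordinates, that is uniformly bounded below on a fixed neighbourhood of $(1,1)$. Van der Corput's lemma [St2, VIII.2.2, Proposition 5] gives, for small $r$ and $t\geq1$,
$$\Big|\iint\psi_r(u)\psi_r(u')e(tF(u,u'))\,du\,du'\Big|\le r^{-C}t^{-1/l}.$$

For $g\in\mathcal S(X,L)$, (2.5) shows that $\theta\cdot\pi(ugu')=tF(u,u')$ for such an $F$ and some $t\ge L^{-C}|D_X\theta|$. With (2.8) we obtain $|I_w(\theta)|\le L^C(r+r^{-C}|D_X\theta|^{-1/l})$. Now optimize in $r$. ∎

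### 2.3. Factorization of weights

**Lemma 2.12.** *Let $X_2=\epsilon X$ and $X_1=(1-\epsilon)X$, where $0<\epsilon<1$. Let $w$ be a weight of type $(X,L)$, and let $R\ge L$. There are random sequences $\nu'$ and $\nu''$, of types $(X_1,R^C)$ and $(X_2,R^C)$, such that*
$$\|w-\mathbb E\,\nu'*\nu''\|_{\ell^1(\Gamma)}\le1/R.$$
*The convolution is taken on $\Gamma$, and $C$ does not depend on $\epsilon$.*

*Proof.* Take $r=R^{-C_1}$ with $C_1$ large. By (2.8), we may replace $w$ by
$$w_r=\int w(g)\,\psi_r*\delta_g*\psi_r\,dg.$$
Since $\int|w|\le L^C$, it suffices to approximate each $W=\psi_r*\delta_g*\psi_r$, with $g\in\mathcal S(X,L)$, to within a large negative power of $R$.

Write $g=k\exp(X)h_0$ with $k\in K$ and $h_0\in B_L$. Put $g_1=k\exp X_1$ and $g_2=\exp(X_2)h_0$.

For small $s$, every $u\in U_sU_s$ equals $\exp(Y_-)\exp(Y_+)$ with $|Y_\pm|\lesssim s$. Here $Y_+$ lies in the sum of the positive root spaces, and $Y_-$ in the sum of the negative root spaces and the centralizer of $\mathfrak a$. The map $\operatorname{Ad}\exp X_1$ does not expand $Y_-$, and $\operatorname{Ad}\exp(-X_2)$ does not expand $Y_+$. Hence
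$$g_1ug_2=u_1gu_2\qquad\text{with }u_1,u_2\in U_{L^Cs}.$$
Translating $\psi_r$ by $u_1$ or $u_2$ changes it by at most $r^{-C}L^Cs$. So, by Lemma 2.9, the functions
$$W_1=\psi_r*\delta_{g_1}*\psi_s,\qquad W_2=\psi_s*\delta_{g_2}*\psi_r$$
satisfy $\|W-W_1*W_2\|_{\ell^1(\Gamma)}\le r^{-C}L^Cs$. Choose $s=R^{-C_2}$ with $C_2$ large.

For $h\in\mathcal F$, put $\nu'_h(\gamma)=W_1(\gamma h^{-1})$ and $\nu''_h(\gamma)=W_2(h\gamma)$. Splitting $G$ into the sets $\mathcal F\gamma$ gives the identity
$$(W_1*W_2)|_\Gamma=\int_{\mathcal F}\nu_h'*\nu_h''\,dh.$$
By Lemma 2.9, both sequences have $\ell^1$ norm at most $R^C$, uniformly in $h$. By (2.3), we may therefore discard all $h\notin B_{R^{C_3}}$ if $C_3$ is large. The remaining sequences have the required types, by (2.1) and Lemma 2.9. ∎

Let $\Gamma$ act on $\mathbb T$ by $(\gamma\xi)\cdot x=\xi\cdot(x\pi(\gamma))$. This action commutes with the dilations. In the notation of the lemma, for $\gamma\in\mathcal S(X_2,L)$,
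$$\widehat{\nu'*\nu''}(\xi)=\sum_{\gamma'\in\Gamma}\nu''(\gamma')\widehat{\nu'}(\gamma'\xi),\qquad\|\xi\|_X\le L^Ce^{C\epsilon|X|}\|\gamma\xi\|_{X_1}.\tag{2.13}$$

### 2.4. Large values

Call $\mathcal X\subset\mathbb T$ an *$(X,L)$-set* if it is $1$-separated for $\|\cdot\|_X$ and some sequence $\nu$ of type $(X,L)$ satisfies $|\widehat\nu|\ge1/L$ on $\mathcal X$. Let $\mathcal N(X,L)$ be the largest size of such a set. Packing gives $\mathcal N(X,L)\lesssim e^{C|X|}$.

By (2.1), a Lipschitz function of $|\kappa(g)-X|$ provides a weight $\omega\ge0$ of type $(X,L^C)$ that majorizes every sequence of type $(X,L)$.

**Lemma 2.14.** *There is $c_1>0$ such that every $(X,L)$-set of diameter at most $Le^{c_1|X|}$ has at most $L^C$ elements.*

*Proof.* We use the duality argument of Halász and Montgomery. For suitable unimodular numbers $z_\xi$,
$$|\mathcal X|/L\le\sum_\gamma\omega(\gamma)\Big|\sum_{\xi\in\mathcal X}z_\xi e(\xi\cdot\pi(\gamma))\Big|.$$
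The Cauchy–Schwarz inequality gives $|\mathcal X|^2\le L^C\sum_{\xi,\xi'}|\widehat\omega(\xi-\xi')|$.

If $c_1$ is small, Lemma 2.10 with $\alpha=0$ and Lemma 2.11 show that
$$|\widehat\omega(\xi-\xi')|\le L^C(1+\|\xi-\xi'\|_X)^{-c}.$$
A ball of radius $t\ge1$ contains $O(t^{d_E})$ points of $\mathcal X$. Therefore $|\mathcal X|^2\le L^C|\mathcal X|^{2-c/d_E}$. ∎

**Lemma 2.15.** *For every $\eta>0$, we have $\mathcal N(X,L)\le L^{C_\eta}e^{\eta|X|}$.*

*Proof.* We claim that, for a small fixed $\epsilon>0$,
$$\mathcal N(X,L)\le L^C\mathcal N\big((1-\epsilon)X,L^C\big).$$
The lemma follows by iterating this $O_\eta(1)$ times and then using the packing bound.

Let $\mathcal X$ and $\nu$ be as in the definition. Write $\nu=\chi\omega$ with $|\chi|\le1$, and apply Lemma 2.12 to $\omega$ with $R=L^C\geq2L$. For $\xi\in\mathcal X$ we obtain
$$\frac1{2L}\le\mathbb E\sum_\gamma|\nu''(\gamma)|\,|\widehat{\nu'_\gamma}(\gamma\xi)|,\qquad\text{where }\nu'_\gamma(\gamma_1)=\nu'(\gamma_1)\chi(\gamma_1\gamma).$$
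Each $\nu'_\gamma$ has type $(X_1,L^C)$.

Sum over $\xi$, and use the bounds $\|\nu''\|_1\le L^C$ and $\|\widehat{\nu_\gamma'}\|_\infty\le L^C$. This yields one $\gamma\in\mathcal S(X_2,L^C)$, one sequence $\nu_\gamma'$ and a set $\mathcal X'\subset\mathcal X$ such that
$$|\mathcal X'|\ge L^{-C}|\mathcal X|,\qquad|\widehat{\nu_\gamma'}|\ge L^{-C}\text{ on }\gamma\mathcal X'.$$
Thus $\gamma\mathcal X'$ is covered by $\mathcal N(X_1,L^C)$ unit balls of $\|\cdot\|_{X_1}$.

By (2.13), the preimage of each ball has $\|\cdot\|_X$-diameter at most $L^Ce^{C\epsilon|X|}$. If $C\epsilon\le c_1$, Lemma 2.14 shows that it contains at most $L^C$ points of $\mathcal X'$. This proves the claim. ∎

### 2.5. Rational approximation

**Proposition 2.16.** *Let $\eta>0$. If $w$ is a weight of type $(X,L)$ and $|\widehat w(\xi)|\ge1/L$, then there is an integer $q\ge1$ with*
$$q+\|q\xi\|_X\le L^{C_\eta}e^{\eta|X|}.$$

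*Proof.* Apply Lemma 2.12 with $R=2L$ and a small $\epsilon$ depending on $\eta$. By (2.13), some pair $\nu',\nu''$ satisfies
$$\Big|\sum_\gamma\nu''(\gamma)\widehat{\nu'}(\gamma\xi)\Big|\ge\frac1{2L}.$$
So $|\widehat{\nu'}(\gamma\xi)|\ge L^{-C}$ for at least $L^{-C}\Delta(X_2)$ elements $\gamma\in\Gamma\cap\mathcal S(X_2,L^C)$.

Use Lemma 2.15 with exponent $\epsilon^2$ and the pigeonhole principle. With $L_1=L^{C_\epsilon}e^{\epsilon^2|X|}$, we find a set $\mathcal A$ of these elements such that
$$|\mathcal A|\ge\Delta(X_2)/L_1,\qquad\|\gamma\xi-\gamma'\xi\|_{X_1}\le2\quad(\gamma,\gamma'\in\mathcal A).$$

*Case 1: $\pi(\mathcal A)$ lies in an affine hyperplane.* Then $\theta\cdot\pi$ is constant on $\mathcal A$ for some $\theta$ with $|D_{X_2}\theta|=1$. The sequence $\nu=\mathbf 1_{\mathcal A}/\Delta(X_2)$ has type $(X_2,L_1)$, and $|\widehat\nu(t\theta)|\ge1/L_1$ for all real $t$.

Every non-zero $b\in\Lambda^*$ satisfies $|D_{X_2}b|\gtrsim e^{c|X_2|}$. Hence the points $t\theta$, for integers $0\le t\le ce^{c|X_2|}$, are $1$-separated. Lemma 2.14 gives $e^{c\epsilon|X|}\le L_1^C$. For small $\epsilon$ this forces $e^{|X|}\le L^{C_\epsilon}$, and then $q=1$ works.

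*Case 2: otherwise.* There are $\gamma_0,\dots,\gamma_{d_E}\in\mathcal A$ such that the vectors $\pi(\gamma_i)-\pi(\gamma_0)\in\Lambda$ form a basis of $E$. By Cramer's rule,
$$q\,\pi(1)=\sum_in_i\big(\pi(\gamma_i)-\pi(\gamma_0)\big)$$
with integers $q\geq1$ and $n_i$ of size at most $L^Ce^{C\epsilon|X|}$. It follows that $q\xi=\sum_in_i(\gamma_i\xi-\gamma_0\xi)$. Consequently
$$\|q\xi\|_X\le e^{C\epsilon|X|}\|q\xi\|_{X_1}\le L^Ce^{C\epsilon|X|}.$$
It remains to take $\epsilon\le\eta/C$. ∎

*Proof of Theorem 2.7.* Let $q=q(\alpha)$ be large. Choose a balanced $X$ with $e^{|X|}=q^A$, where $A$ is a large constant. By Lemma 2.9, $w=\psi_{r_0}*\delta_{\exp X}*\psi_{r_0}$ is a weight of type $(X,C)$ with integral $1$. Lemma 2.10 gives $|\widehat w(\alpha)-\mathfrak G(\alpha)|\le1/q$.

Put $\eta=1/(4A)$ and $c'=1/(4C_\eta)\le1$. If $|\mathfrak G(\alpha)|\ge2q^{-c'}$, then Proposition 2.16 with $L=q^{c'}$ gives $q'\geq1$ with $q'+\|q'\alpha\|_X\le q^{1/2}$. But $q'\alpha\ne0$, so $\|q'\alpha\|_X\gtrsim q^{cA-1}\geq q$. This contradiction proves the first assertion.

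For the second, apply Proposition 2.16 with a small fixed $\eta$. It gives $\xi=\alpha+\theta$ with $q(\alpha),|D_X\theta|\le L^Ce^{\eta|X|}$. Lemmas 2.10 and 2.11 yield
$$1/L\le L^Cq(\alpha)^{-c}(1+|D_X\theta|)^{-c}+L^Ce^{-c|X|}.$$
If the first term on the right is the larger, we are done. Otherwise $e^{|X|}\le L^C$, and the conclusion holds with $\alpha=0$. ∎

## 3. Variational estimates for discrete convolution operators: general theory

We keep the lattice $\Lambda\subset E$, and identify it with $\mathbb Z^{d_E}$ when quoting multiplier theorems. Fix constants $0<c_0\le1\le C_0$. For integers $j\geq0$, let $D_j=\operatorname{diag}(e^{s_i+t_ij})$ in an orthonormal basis of $E^*$, where $s_i\ge0$ and $c_0\le t_i\le C_0$.

**Definition 3.1.** Let $\mu_j$ be functions on $\Lambda$ with $\|\mu_j\|_1\le C_0$, and put $m_j(\xi)=\sum_x\mu_j(x)e(\xi\cdot x)$. We call $(\mu_j)$ *admissible* if there are Fourier transforms $\Phi_j$ of probability measures on $E$ such that the following conditions hold.

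- **(A)** $|\Phi_j(\theta)-1|\le C_0|D_j\theta|^{c_0}$ and $|\Phi_j(\theta)|\le C_0|D_j\theta|^{-c_0}$.
- **(B)** $|\mathfrak G(\alpha)|\le C_0q(\alpha)^{-c_0}$.
- **(C)** $|m_j(\alpha+\theta)-\mathfrak G(\alpha)\Phi_j(\theta)|\le C_0(q(\alpha)+|D_j\theta|)^{C_0}e^{-c_0j}$.
- **(D)** If $L\geq2$ and $|m_j(\xi)|\ge1/L$, then $\xi=\alpha+\theta$ with $q(\alpha)+|D_j\theta|\le L^{C_0}$.

**Theorem 3.2.** *If $(\mu_j)$ is admissible and $1<p<\infty$, then*
$$\|\mathcal V(\mu_j*f)\|_{\ell^p}\le C\|f\|_{\ell^p},$$
*where $C$ depends only on $p,c_0,C_0$ and $\Lambda$. Moreover, $m_j(\xi)\to\mathfrak G(\xi)$ if $\xi$ has finite order, and $m_j(\xi)\to0$ otherwise.*

The last sentence follows at once from (C) and (D). For the inequality we use three known results.

**Ionescu–Wainger theorem** [MSZ, Theorem 2.1]. Let $\varrho>0$. There are increasing sets of integers $\mathcal P_S$ with
$$\{1,\dots,S\}\subset\mathcal P_S\subset[1,\max(S,e^{S^\varrho})],\qquad\operatorname{lcm}\mathcal P_S\le3^S,$$
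and the following property. Put $\mathcal U_S=\{\alpha:q(\alpha)\in\mathcal P_S\}$, and let $p$ or $p'$ be an even integer. Let $\Theta$ be a multiplier with values in the operators between two separable Hilbert spaces, supported in the centred cube of side $e^{-S^\varrho}$. Then, for $S\geq2$, the multiplier $\sum_{\alpha\in\mathcal U_S}\Theta(\cdot-\alpha)$ has $\ell^p$ norm $O(\log S)\|\Theta\|_{(p)}$.

**Sampling principle** [MSW, Corollary 2.1]. Let $1\le p\le\infty$. Let $\Theta$ take values in the operators between two finite-dimensional Banach spaces, and be supported in the centred cube of side $1/Q$. Then $\sum_{Q\alpha=0}\Theta(\cdot-\alpha)$ has $\ell^p$ norm $O(\|\Theta\|_{(p)})$, uniformly in $Q$ and in the spaces.

**Rademacher–Menshov inequality** [LL, MT].
$$V^2(a_j:0\le j\le2^s)\le\sqrt2\sum_{i=0}^s\Big(\sum_{0\le l<2^{s-i}}|a_{(l+1)2^i}-a_{l2^i}|^2\Big)^{1/2}.$$

### 3.1. Choice of parameters

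Fix an even integer $p_0>\max(p,p')$. There is $\vartheta\in(0,1]$ such that all scalar multipliers satisfy $\|m\|_{(p)}\le\|m\|_\infty^\vartheta\|m\|_{(p_0)}^{1-\vartheta}$. Put $\varrho=\vartheta/(6C_0)$ and $\epsilon=c_0/(4C_0)$. Let $0<\epsilon_1<\epsilon$ be small in terms of $p_0$, $c_0$ and $d_E$.

Choose a smooth $\phi:E^*\to[0,1]$ equal to $1$ on the unit ball and supported in the ball of radius $2$. Set
$$\phi_j(\theta)=\phi(e^{-\epsilon j}D_j\theta),\qquad\tilde\phi_j(\theta)=\phi_j(\theta/2),\qquad\Theta_j=\Phi_j\phi_j.$$
Then $\tilde\phi_J\phi_j=\phi_j$ for $j\ge J$, and $\tilde\phi_j$ is supported where $|\theta|\le4e^{-3c_0j/4}$.

The multiplier $\Phi_j-\Theta_j$ has norm $O(1)$ on $L^1$, and it is $O(e^{-cj})$ by (A). Its $L^p$ norms are therefore summable in $j$, for every $1<p<\infty$. So both estimates of Lemma A.1 hold with $\Theta_j$ in place of $\Phi_j$.

The letter $S$ runs over $2,4,8,\dots$. Put $\Sigma_2=\mathcal U_2$, and $\Sigma_S=\mathcal U_S\setminus\mathcal U_{S/2}$ for $S>2$. Let $j_S=\lceil S^{2\varrho}\rceil+C_1$ with $C_1$ a large integer. For $j\ge j_S$ we then have three facts:

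- all orders in $\mathcal P_S$ are at most $e^{\epsilon_1j}$;
- the functions $\tilde\phi_j(\cdot-\alpha)$, for $\alpha\in\mathcal U_S$, have disjoint supports;
- $\tilde\phi_j$ is supported in the cube of side $e^{-S^\varrho}$.

For $j\geq j_S$, define
$$n_{S,j}=\sum_{\alpha\in\Sigma_S}\mathfrak G(\alpha)\Theta_j(\cdot-\alpha),\quad\Xi_{S,j}=\sum_{\alpha\in\Sigma_S}\Theta_j(\cdot-\alpha),\quad\Pi_{S,j}=\sum_{\alpha\in\Sigma_S}\mathfrak G(\alpha)\tilde\phi_j(\cdot-\alpha).$$
Put $n_{S,j}=0$ for $j<j_S$. Note that $n_{S,j}=\Pi_{S,J}\Xi_{S,j}$ whenever $j\ge J\ge j_S$.

### 3.2. Arithmetic factors

**Lemma 3.3.** *For $J\ge j_S$, we have $\|\Pi_{S,J}\|_{(p_0)}\lesssim\log S$ and $\|\Pi_{S,J}\|_{(p)}\lesssim S^{-c_0\vartheta}\log S$.*

*Proof.* As in [MSZ, Tr], we compare $\mathfrak G$ with an average at a smaller scale. Let $k=\lfloor J/2\rfloor$ and $\tilde\Xi=\sum_{\alpha\in\Sigma_S}\tilde\phi_J(\cdot-\alpha)$.

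On the support of $\tilde\phi_J$ we have $|D_k\theta|\le4e^{-c_0J/4}$. Hence (A) and (C) give
$$\|\Pi_{S,J}-m_k\tilde\Xi\|_\infty\lesssim e^{-c_0^2J/4}.$$
Treating each fraction separately, we see that the same multiplier has norm $O(e^{(d_E+1)\epsilon_1J})$ on $\ell^1$. By interpolation and the choice of $\epsilon_1$, its norm on $\ell^{p_0}$ is $O(1)$.

The Ionescu–Wainger theorem gives $\|m_k\tilde\Xi\|_{(p_0)}\lesssim\log S$, which proves the first bound. The second follows because $\|\Pi_{S,J}\|_\infty\lesssim S^{-c_0}$ by (B). ∎

### 3.3. Error terms

**Lemma 3.4.** *The multipliers $\mathcal E_j=m_j-\sum_Sn_{S,j}$ satisfy $\sum_j\|\mathcal E_j\|_{(p)}\lesssim1$.*

*Proof.* We may assume that $j$ is large. Let $S_*$ be the largest $S$ with $j_S\le j$, so that $S_*$ is comparable to $j^{1/(2\varrho)}$.

If $\xi=\alpha+\theta$ with $\alpha\in\mathcal U_{S_*}$ and $\phi_j(\theta)\ne0$, then (A) and (C) give $|\mathcal E_j(\xi)|\lesssim e^{-cj}$. At every other point $\mathcal E_j=m_j$, and (D) gives $|m_j|\le S_*^{-1/C_0}$. Thus $\|\mathcal E_j\|_\infty\lesssim j^{-3/\vartheta}$.

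Lemma 3.3 and the Ionescu–Wainger theorem give $\|n_{S,j}\|_{(p_0)}\lesssim(\log S)^2$. Hence $\|\mathcal E_j\|_{(p_0)}\lesssim(\log j)^3$. Interpolation yields $\|\mathcal E_j\|_{(p)}\lesssim j^{-3}(\log j)^3$. ∎

### 3.4. Small and large scales

Put $J_S=j_S+C_2S$, where $C_2$ is a large power of $2$, so that $\tilde\phi_{J_S}$ is supported in the cube of side $3^{-S}/4$.

For $j_S\le j\le J_S$, write $n_{S,j}=\Pi_{S,j_S}\Xi_{S,j}$. The Rademacher–Menshov inequality bounds $\mathcal V(\operatorname{Op}(\Xi_{S,j})f)$ on this range by its first term and $O(\log S)$ square functions. Each square function comes from an $\ell^2$-valued multiplier $(\Theta_{j_{l+1}}-\Theta_{j_l})_l$. Apply Lemma A.1 and the Ionescu–Wainger theorem at $p_0$ and $p_0'$, and interpolate. This shows that each term has $\ell^p$ norm $O(\log S)\|f\|_p$.

For $j\ge J_S$, put $Q=\operatorname{lcm}\mathcal P_S$. The support condition gives
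$$n_{S,j}=\Pi_{S,J_S}\sum_{Q\alpha=0}\Theta_j(\cdot-\alpha).$$
By Lemma A.1 and the sampling principle, the second factor satisfies the $\mathcal V$ estimate with constant $O(1)$. Here we first restrict to finitely many $j$ and then use monotone convergence.

Combining the two ranges with Lemma 3.3, we obtain
$$\|\mathcal V(\operatorname{Op}(n_{S,j})f)\|_p\lesssim S^{-c_0\vartheta}(\log S)^3\|f\|_p.$$
This is summable over dyadic $S$. Together with Lemma 3.4, it proves Theorem 3.2. ∎

## 4. Applications to symmetric varieties

Until the last paragraph we consider a single orbit $V=\Gamma v$.

### 4.1. Decomposition of balls

We use the structure theory in [Sch, Chapters 7 and 8]. Let $\mathfrak b$ be a maximal abelian subspace of $\{X\in\mathfrak p:\sigma X=-X\}$, and choose $\mathfrak a\supset\mathfrak b$. Since $\sigma$ is an isometry, the components of any $X\in\mathfrak b$ in the simple ideals have equal length.

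Normalize Haar measure on $H$ by $\operatorname{vol}_H(\mathcal F_H)=1$. The quotient measure on $G/H\cong Gv$ is the image, under $(k,X)\mapsto k\exp(X)v$, of
$$dk\,\mathcal J(X)\,dX,\qquad\mathcal J(X)=c\prod_{\beta>0}|\sinh\beta(X)|^{m_\beta^+}(\cosh\beta(X))^{m_\beta^-}.\tag{4.1}$$
Here $\beta$ runs over the positive roots of $\mathfrak b$ in $\mathfrak g$, and $m_\beta^++m_\beta^-=\dim\mathfrak g_\beta$.

For $X\in\mathfrak b$, let $\mathfrak g_{\le0}$ be the sum of the eigenspaces of $\operatorname{ad}X$ with non-positive eigenvalue. Since $\sigma\mathfrak g_\beta=\mathfrak g_{-\beta}$, we have $\mathfrak g=\mathfrak g_{\le0}+\operatorname{Lie}H$. This gives the wavefront lemma of [EM]: for small $s$,
$$gU_s\subset U_{Cs}\,gH\qquad(g=k\exp X,\ k\in K,\ X\in\mathfrak b).\tag{4.2}$$

Decompose $v=\sum_\chi v_\chi$ into non-zero weight vectors for $\mathfrak b$, and put $\ell(X)=\max_\chi\chi(X)$. Then $\|k\exp(X)v\|$ is comparable to $e^{\ell(X)}$.

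Moreover, $\ell(X)>0$ for $X\ne0$. Indeed, suppose $\ell(X)\le0$. The relation $\mathfrak g=\mathfrak g_{\le0}+\operatorname{Lie}H$ shows that $X$ has only non-positive eigenvalues on the $\mathfrak g$-module generated by $v$. Its trace there is zero, so $Xv=0$, and hence $X=0$.

Let $\operatorname{Vol}(N)$ be the measure of $\{y\in Gv:\|y\|\le N\}$. Let $\varsigma_N$ be the law of $g=k\exp X$ under the measure (4.1), restricted to $\|gv\|\le N$ and normalized. The first part of the next lemma is known [GOS], but it comes out of the same computation as the second.

**Lemma 4.3.** *We have $\operatorname{Vol}(N)\sim cN^a(\log N)^{b-1}$ for some $c,a>0$ and $b\geq1$. Moreover, there is a finite measure space $Z$ such that, for large $N$ and all $F\geq0$,*
$$\int F\,d\varsigma_N=\int_Zp_N(z)\,F\big(k_z\exp(X_z+j_z(N)u_z)\big)\,dz.$$
*Here $0\le p_N\le1$ and $k_z\in K$. The vectors $X_z,u_z\in\mathfrak b$ lie in a common closed Weyl chamber of $\mathfrak a$, and $c\le|u_z|\le C$. The integers $j_z(N)\ge0$ tend to infinity with $N$.*

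*Proof.* Split $\mathfrak b$ into finitely many simplicial cones, on each of which $\ell$ is linear and each of which lies in a closed Weyl chamber. Consider one cone, with $\rho$ defined by its chamber. On it, $\mathcal J\lesssim e^{2\rho}$.

Choose generators $e_i$ with $\ell(e_i)=1$. Order them so that the numbers $a_i=2\rho(e_i)>0$ satisfy $a_1=\dots=a_b=a$ and $a_i<a$ for $i>b$. Given $t\geq1$, parametrize the cone by
$$X=(t-x-\ell(Y))u+Y,\qquad x+\ell(Y)\le t.$$
Here $u$ lies in the simplex with vertices $e_1,\dots,e_b$, and $Y$ lies in the cone spanned by the other generators. Thus $x=t-\ell(X)$.

If $|t-\log N|\le1$, the condition $\|k\exp(X)v\|\le N$ forces $x\ge-C$. In this range,
$$\mathcal J(X)\,dX=c\,(t-x-\ell(Y))^{b-1}\mathcal J(X)\,dx\,du\,dY\lesssim t^{b-1}e^{at}\,e^{-ax-c|Y|}\,dx\,du\,dY,$$
and $e^{-ax-c|Y|}$ is integrable.

First take $t=\log N\to\infty$, with $k,x,u,Y$ fixed. The quantity $e^{-2\rho(X)}\mathcal J(X)$ converges, and its limit is positive for almost all $(u,Y)$. The vector $e^{-\ell(X)}\exp(X)v$ converges to a non-zero vector independent of $x$. So the indicator of the ball converges for all but one value of $x$. By dominated convergence, the cone contributes $(c+o(1))t^{b-1}e^{at}$ with $c>0$. Summing over the cones proves the first assertion.

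Next take $t=\lceil\log N\rceil$. Let $Z$ be the disjoint union, over the cones, of the sets of quadruples $z=(k,x,u,Y)$ with $x\ge-C$. Give it the measure $Ce^{-ax-c|Y|}\,dk\,dx\,du\,dY$. With $j_0=\lceil x+\ell(Y)\rceil$, put
$$k_z=k,\qquad u_z=u,\qquad X_z=(j_0-x-\ell(Y))u+Y,\qquad j_z(N)=\max(0,t-j_0).$$
Let $p_N$ be the resulting density of $\varsigma_N$, which vanishes when $t<j_0$. It is at most $1$ because $\operatorname{Vol}(N)\gtrsim t^{b-1}e^{at}$ for each cone. ∎

### 4.2. Conditions (A)–(D)

Fix small numbers $0<s<r$. For $g=k\exp X$ with $X\in\mathfrak b$, put
$$W_g=\psi_r*\delta_g*\psi_s,\qquad w_g(g')=\int_{\mathcal F_H}W_g(g'h^{-1})\,dh,$$
and define
$$\mathbf A_gf(x)=\sum_{\gamma\in\Gamma}w_g(\gamma)f(T^{P(\gamma v)}x).$$
Note that $w_g$ is a probability density on $G$.

**Proposition 4.4.** *Let $g_j=k_z\exp(X_z+ju_z)$, with $z\in Z$. For $1<p<\infty$ and $f\in L^p(\mathcal M)$,*
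$$\|\mathcal V(\mathbf A_{g_j}f)\|_p\le C_{p,r,s}\|f\|_p,$$
*uniformly in $z$. The sequence $\mathbf A_{g_j}f$ converges almost everywhere to a function $f^*$ that does not depend on $z$, $r$ or $s$.*

*Proof.* Here constants may depend on $r$ and $s$. We apply Section 2 with the chamber containing $X_z$ and $u_z$. The vectors $X_j=X_z+ju_z$ are balanced, and $|X_j|\gtrsim j$. By (2.5), the dilations $D_j=D_{X_j}$ have the form required in Section 3.

Let $\mu_j$ be the image of $w_{g_j}|_\Gamma$ under $\pi$, and put $\Phi_j=I_{w_{g_j}}$. Lemma 2.9 gives $\|\mu_j\|_1\lesssim1$.

Let $w_j^R$ be defined like $w_{g_j}$, but with the integral restricted to $h\in B_R$. Conjugation by such an $h$ has norm at most $R^C$. Thus Lemma 2.9 shows that $w_j^R$ is a weight of type $(X_j,R^C)$. By the same lemma and (2.3),
$$\|w_{g_j}-w_j^R\|_{L^1(G)}+\|w_{g_j}-w_j^R\|_{\ell^1(\Gamma)}\lesssim R^{-c}.$$
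We now check the four conditions.

- **(A)** By (2.5) and Lemma 2.11,
$$|\Phi_j(\theta)-1|\lesssim R^{-c}+R^C|D_j\theta|,\qquad|\Phi_j(\theta)|\lesssim R^{-c}+R^C|D_j\theta|^{-c}.$$
Optimize in $R$.
- **(B)** This is the first part of Theorem 2.7.
- **(C)** Apply Lemma 2.10 to $w_j^R$, with $R=2e^{c'|X_j|}$ and $c'$ small.
- **(D)** Take $R=L^C$ so that the truncation error is at most $1/(2L)$, and apply Theorem 2.7 to $w_j^R$.

So Theorem 3.2 applies, uniformly in $z$.

Let $\Lambda_0\subset\Lambda$ be the lattice generated by the elements $\pi(\gamma)-\pi(1)$. The components of $P(gv)$ are integer linear combinations of the entries of $\tau(g)$. Hence there is a linear map $\mathcal L:E\to\mathbb R^d$ with
$$\mathcal L(\Lambda_0)\subset\mathbb Z^d,\qquad P(gv)=P(v)+\mathcal L(\pi(g)-\pi(1)).$$
The translates of the $\mu_j$ by $-\pi(1)$ are supported in $\Lambda_0$, and they satisfy the same inequality on $\ell^p(\Lambda_0)$. Calderón's transference principle [Ca], for the action $\lambda\mapsto T^{\mathcal L\lambda}$ of $\Lambda_0$, gives the $\mathcal V$ estimate. Almost everywhere convergence follows.

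On $L^2$, the spectral multiplier of $\mathbf A_{g_j}$ at $\xi\in\mathbb R^d$ is $m_j(\xi\circ\mathcal L)$, up to a unimodular factor depending only on $\xi$. Its limit is given by Theorem 3.2 and does not depend on $z,r,s$. So the same holds for $f^*$, first for $f\in L^2\cap L^p$ and then for $f\in L^p$ by density. ∎

### 4.3. Proof of Theorem 1.5

Put $\tilde{\mathbf M}_Nf=\int\mathbf A_gf\,d\varsigma_N(g)$. For large $N$, Lemma 4.3 gives
$$|\tilde{\mathbf M}_Nf|\le\int_Z\sup_j|\mathbf A_{k_z\exp(X_z+ju_z)}f|\,dz.$$
By Proposition 4.4 and Minkowski's inequality, the right side has $L^p$ norm $O(\|f\|_p)$. Since $\int_Zp_N=1$, we also have
$$|\tilde{\mathbf M}_Nf-f^*|\le\int_Z|\mathbf A_{k_z\exp(X_z+j_z(N)u_z)}f-f^*|\,dz.$$
By Fubini's theorem and dominated convergence in $z$, this tends to zero almost everywhere.

It remains to remove the smoothing. For a function $\phi$ on $G$, write $\overline\phi(gv)=\int_H\phi(gh)\,dh$. Unfolding $\mathcal F_H$ gives $\sum_{\gamma:\,\gamma v=y}w_g(\gamma)=\overline{W_g}(y)$ for $y\in V$. Therefore
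$$\tilde{\mathbf M}_Nf(x)=\frac1{\operatorname{Vol}(N)}\sum_{y\in V}\Omega_N(y)f(T^{P(y)}x),\qquad\Omega_N=\operatorname{Vol}(N)\int\overline{W_g}\,d\varsigma_N(g).$$

The function $\overline{\phi*\delta_g}$ depends only on $gH$. So (4.2) gives
$$\big|\overline{W_g}-\overline{\psi_r*\delta_g}\big|\le r^{-C}s\;\overline{\mathbf 1_{B_4}*\delta_g}.$$
By (4.1) and the quotient integral formula,
$$\operatorname{Vol}(N)\int\overline{\phi*\delta_g}(y)\,d\varsigma_N(g)=\int_G\phi(u)\mathbf 1_{\{\|u^{-1}y\|\le N\}}\,du.$$
Choose $s$ small in terms of $r$. These two formulas, together with (4.2) for the support, show that
$$(1-r)\mathbf 1_{\{\|y\|\le(1-Cr)N\}}\le\Omega_N(y)\le(1+r)\mathbf 1_{\{\|y\|\le(1+Cr)N\}},$$
with $C$ independent of $r$.

Put $N_\pm=N/(1\mp Cr)$. For $f\ge0$ and large $N$, the volume asymptotics now give
$$(1-C'r)\,\tilde{\mathbf M}_{N_-}f\le\frac{|V_N|}{\operatorname{Vol}(N)}\,\mathbf M_Nf\le(1+C'r)\,\tilde{\mathbf M}_{N_+}f.\tag{4.5}$$
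In the one-point system, $f=1$ has $f^*=\mathfrak G(0)=1$. Letting $r\to0$ in (4.5) therefore recovers $|V_N|\sim\operatorname{Vol}(N)$.

With one fixed $r$, (4.5) gives the maximal inequality, since bounded $N$ contribute only finitely many averages. Letting $r\to0$ along a sequence shows that $\mathbf M_Nf\to f^*$ almost everywhere. Convergence in $L^p$ follows by domination. The map $P$ entered the constants only through $\tau$, which depends only on $\deg P$.

Suppose that $P(Gv)$ lies in no affine hyperplane. Then $\mathcal L(\Lambda_0)$ has finite index in $\mathbb Z^d$, so $\xi\circ\mathcal L$ has finite order in $\mathbb T$ only if $\xi\in\mathbb Q^d$. The limiting spectral multiplier therefore vanishes off $\mathbb Q^d$. Under the ergodicity hypothesis there is no non-trivial rational eigenvalue, and $f^*=\int f\,d\mathfrak m$.

Finally, let $V$ be a finite union of orbits. Then $\mathbf M_N$ is a convex combination of the averages over the individual orbits. Each orbit has a counting function asymptotic to some $cN^a(\log N)^{b-1}$, so the coefficients converge. This completes the proof of Theorems 1.5 and 1.2. ∎

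## Appendix A. Continuous estimates

The following lemma is proved by the bootstrap of Duoandikoetxea and Rubio de Francia [DR]. We give the argument because we need constants that are uniform in the dilations.

**Lemma A.1.** *Assume (A). For $1<p<\infty$ and $0\le j_1<j_2<\cdots$,*
$$\|\mathcal V(\operatorname{Op}(\Phi_j)f)\|_{L^p}+\Big\|\Big(\sum_l|\operatorname{Op}(\Phi_{j_{l+1}}-\Phi_{j_l})f|^2\Big)^{1/2}\Big\|_{L^p}\le C\|f\|_{L^p},$$
*where $C$ depends only on $p,c_0,C_0$ and $d_E$.*

*Proof.* For $j\in\mathbb Z$, put
$$\mathfrak q_j(\theta)=\sum_i|(D_j\theta)_i|^{c_0/t_i}=e^{c_0j}\mathfrak q_0(\theta),\qquad\mathsf H_j=\operatorname{Op}(e^{-\mathfrak q_j}).$$
The exponents $c_0/t_i$ lie in $(0,1]$, so the $\mathsf H_j$ belong to a symmetric diffusion semigroup. They satisfy both estimates with constants depending only on $p$, by [JR] and by Stein's theorem on multipliers of Laplace transform type [St1, Chapter IV].

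It thus suffices to bound the square function $(\sum_{j\geq0}|\mathsf B_jf|^2)^{1/2}$, where $\mathsf B_j=\operatorname{Op}(\Phi_j)-\mathsf H_j$.

Let $\mathsf L_j=\mathsf H_{j-1}-\mathsf H_j$, so that $\sum_{j\in\mathbb Z}\mathsf L_j=I$. The symbols of $\mathsf B_j$ and $\mathsf L_j$ are $O(\min(\mathfrak q_j,\mathfrak q_j^{-1})^c)$. By Plancherel's theorem,
$$\Big\|\Big(\sum_j|\mathsf B_j\mathsf L_{j+k}f|^2\Big)^{1/2}\Big\|_2\lesssim e^{-c|k|}\|f\|_2.\tag{A.2}$$
Summing over $k$ settles the case $p=2$.

Suppose that the square function is bounded on $L^{p_1}$ for some $1<p_1\le2$. Then so is $\sup_j|\operatorname{Op}(\Phi_j)f|$. By positivity, the map $(f_j)\mapsto(\mathsf B_jf_j)$ is bounded on $L^{p_1}(\ell^\infty)$ and on $L^1(\ell^1)$. Hence it is bounded on $L^{p_2}(\ell^2)$, where $2/p_2=1+1/p_1$. By reflection and duality, it is also bounded on $L^{p_2'}(\ell^2)$.

The square function of the $\mathsf L_j$ is bounded on every $L^p$ with $1<p<\infty$. So (A.2) holds on $L^{p_2}$ and $L^{p_2'}$ without the decay factor. Interpolating and summing over $k$ gives the result for $p_2<p<p_2'$. Finitely many repetitions reach any given $p\in(1,\infty)$. ∎
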